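# Deligne's conjecture for the even symmetric powers of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Deligne's conjecture on critical values for all even symmetric powers of an elliptic curve over $\mathbb Q$. The main tool is a rationality theorem for the Rankin–Selberg pairing of two Eisenstein cohomology classes. It gives a cross-ratio formula for central values that needs no lower bound on the gaps between Hodge numbers.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve without complex multiplication. Put $\Omega_E=\int_{E(\mathbb C)}|\omega\wedge\bar\omega|$, where $\omega\ne0$ is a rational invariant differential.

**Theorem A.** *Let $j\ge1$, and let $\eta$ be the character of an imaginary quadratic field $K_0=\mathbb Q(\sqrt{-D})$. Then*
$$L(j+1,\mathrm{Sym}^{2j}E\otimes\eta^{j+1})\in\mathbb Q^\times\cdot D^{(j+1)/2}\,\pi^{1-j(j-1)/2}\,\Omega_E^{\,j(j+1)/2}.$$

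The right side is Deligne's period [De, Prop. 7.7]. For odd $j$ the twist is trivial; for example, $L(4,\mathrm{Sym}^6E)\in\mathbb Q^\times\pi^{-2}\Omega_E^6$. The critical integers are then $j$ and $j+1$, and the conjecture is compatible with the functional equation [De, §5]. For even $j$ the untwisted motive has no critical integer, and the theorem treats its odd quadratic twists. The CM case follows from [Bl]. Thus **Deligne's conjecture holds for every even symmetric power of every elliptic curve over $\mathbb Q$.** We do not treat odd symmetric powers, whose only critical value is central.

**Previous results.** For a newform of weight $k$, the conjecture for $\mathrm{Sym}^n$ is classical when $n=1$, and is due to Zagier and Sturm when $n=2$. Garrett–Harris, Morimoto and Chen treated small $n$ under lower bounds on $k$; see the introduction of [Ch]. The best general result is Chen's theorem for all $n$ and $k\ge5$ [Ch]. He also proved the case $n=4$, $k\ge3$. In weight two, no even $n>2$ was known for non-CM forms, to my knowledge. The difficulty is that the Hodge numbers are consecutive, so the auxiliary Rankin–Selberg values are central and may vanish. For the same reason, the related formulas of Grobner–Lin [GL] assume non-vanishing hypotheses in small weight.

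**Method.** We use Eisenstein cohomology, as does HosseiniJafari [HJ], whose method extends that of Harder–Raghuram [HR]. An Eisenstein class cut out by Hecke operators is rational, and this controls a *product* of $L$-values. We then choose the weights so as to isolate a single factor. We apply this to two Eisenstein classes, on $\mathrm{GL}_{N+1}$ and $\mathrm{GL}_N$. Isolating a factor gives the cross-ratio formula, Theorem B in §6.

The use of cross-ratios and of comparison with a CM form is due to Chen [Ch], whose formula over $\mathbb Q$ requires large gaps. Pairing one Eisenstein class with a cusp form goes back to Mahnkopf [Ma]. Our other ingredients are:

- an Eisenstein version of the Asai period relation of Grobner–Harris–Lapid [GHL] (§4);
- a non-vanishing theorem, proved with Poincaré series in the manner of [PS] (§5);
- Taylor's two-prime switch (§7).

## 2. Conventions

Fix $K_0\subset\mathbb C$. Let $F$ be totally real of degree $d$, and let $K=FK_0$. The embeddings extending $K_0\subset\mathbb C$ identify each archimedean completion of $K$ with $\mathbb C$. We also write $\eta$ for the character of $K/F$, and $A^*$ for the conjugate dual of $A$.

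A *type* is a finite subset of $\mathbb Z$ or of $\frac12+\mathbb Z$; that coset is its *parity*. A cuspidal representation over $K$ is *pure of type $\mathfrak a$* if it is a finite-order twist of a conjugate self-dual one and has parameter $\bigoplus_{a\in\mathfrak a}(z/\bar z)^a$ at every infinite place. An isobaric sum of these, with disjoint types of one parity, is also called pure. Its type is the union.

Fix a conjugate self-dual character $\xi$ of $K_0$ of type $\{\frac12\}$, and pull it back to $K$ by the norm. After twisting by a power of $\xi$, a pure cuspidal representation is regular algebraic. It is therefore tempered everywhere [Ca] and has Galois representations with local-global compatibility [BLGGT, Thm. 2.1.1].

A *mixed* representation is $\Sigma=\Sigma_0\boxplus\Sigma_1|\cdot|^{1/2}$, with $\Sigma_0,\Sigma_1$ pure of opposite parities. Either may be empty. Its parity is that of $\Sigma_0$. Its *positions* $s_1>\dots>s_N$ are the elements of the two types. Put $\epsilon_i=0$ or $\frac12$ according as $s_i$ comes from $\Sigma_0$ or $\Sigma_1$. For example,
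$$\chi_x=\xi^{2x}|\cdot|^{1/2}$$
has the single position $x$. Call $\Sigma$ *cohomological* if its parity is $\frac{N-1}2+\mathbb Z$ and both sequences $s_i\pm\epsilon_i$ are strictly decreasing.

All automorphic $L$-functions are partial, unless stated otherwise. They omit the places above a sufficiently large finite set $S$ of places of $\mathbb Q$. If $A$ is pure of type $\mathfrak a$, and $\Sigma$ has the opposite parity and no position in $-\mathfrak a$, put
$$[A,\Sigma]=L(\tfrac12,A\times\Sigma)=L(\tfrac12,A\times\Sigma_0)\,L(1,A\times\Sigma_1).$$
The last factor is finite and non-zero, by Jacquet–Shalika and Shahidi.

Fix $\sigma\in\mathrm{Aut}(\mathbb C/K^{\rm gal})$. If $A$ is pure of parity $\delta+\mathbb Z$, define ${}^\sigma\!A$ by applying $\sigma$ to the Satake parameters of $A|\cdot|^\delta$. It exists by [Cl], and is pure of the same type. Conjugate mixed representations part by part.

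For an expression $x$ in $L$-values, $x^\sigma$ is the same expression for the conjugate representations. If $x$ and $x^\sigma$ are non-zero, put
$$x^\flat=\sigma(x)/x^\sigma .$$
This is multiplicative in $x$. It is independent of $S$, because the unramified Euler factors that occur below are finite, non-zero and $\sigma$-equivariant.

## 3. Pairing two Eisenstein classes

### 3.1. Rationality of the classes

Let $X_N$ be the tower of locally symmetric spaces of $\mathrm{GL}_N/K$, formed with $K_\infty=\mathbb R_{>0}U(N)^d$. Put $b_N=dN(N-1)/2$.

For $\Sigma$ cohomological, let $V_\Sigma$ be the algebraic representation whose dual has the infinitesimal character of $\Sigma_\infty$. It is defined over $K^{\rm gal}$, so $\sigma$ acts semilinearly on $H^*(X_N,V_\Sigma)$. Whittaker models $\mathcal W$ are taken with respect to a non-trivial character $\psi$ of $\mathbb A_K/(K+\mathbb A_F)$, or its inverse.

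**Lemma 3.1.** *Eisenstein series realize $\Sigma$ as an irreducible generic space of automorphic forms. The space $H^{b_N}(\mathfrak g,K_\infty;\mathcal W(\Sigma_\infty)\otimes V_\Sigma)$ is a line. A generator gives an isomorphism $\Phi_\Sigma$ from $\mathcal W(\Sigma_f)$ onto the generalized Hecke eigenspace of $\Sigma$ in $H^{b_N}(X_N,V_\Sigma)$.*

*Proof.* Induce from a parabolic $P$, putting the constituents of $\Sigma_1|\cdot|^{1/2}$ first. At finite places the induced representation is irreducible, since the exponents of the tempered pieces differ by less than $1$. At infinity, each ratio of two inducing characters is $z^p\bar z^q$ with $pq<0$, which also gives irreducibility.

No constituent is a twist of another by a power of $|\cdot|$. The constant terms consist of holomorphic normalized operators and ratios of completed Rankin–Selberg functions $L(s)/L(1+s)$ at $s\in\{0,\frac12\}$. So the Eisenstein series is holomorphic at our point. Its Whittaker coefficient is a product of Jacquet integrals divided by the values $L(1+s)$, and is non-zero.

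By [Fr], [FS] and strong multiplicity one, the generalized eigenspace is the relative Lie algebra cohomology of the span of all Taylor coefficients of these Eisenstein series. The constant term along $P$ identifies this span with the representation induced from the cuspidal datum tensored with the polynomial ring $\mathbb C[\mathfrak a_P^G]$.

At infinity this is induced from a Borel subgroup. In Kostant's theorem exactly one Weyl element contributes. It has length $b_N$, because the exponents of $z$ and of $\bar z$ are oppositely ordered. By [BW, III.3.3] the cohomology in degree $b_N+i$ is $\Sigma_f\otimes H^i(\mathfrak a_0,\mathbb C[\mathfrak a_P^G])$. Here $\mathfrak a_0$ is the split part of the archimedean diagonal torus modulo $\mathbb R$, acting by translations. For $i=0$ we obtain the constants. The same calculation without polynomials gives the line. ∎

We choose the generator to depend only on $\Sigma_\infty$. Let $u\in\hat{\mathbb Z}^\times$ satisfy $\sigma\psi(x)=\psi(ux)$ for finite adeles $x$, and put
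$${}^\sigma W(g)=\sigma\big(W(\mathrm{diag}(u^{1-N},\dots,u^{-1},1)\,g)\big).$$
This maps $\mathcal W(\Sigma_f)$ onto $\mathcal W({}^\sigma\Sigma_f)$. Since $\sigma$ permutes the Hecke eigenspaces, Schur's lemma gives $c(\Sigma)\in\mathbb C^\times$ with
$$\sigma(\Phi_\Sigma W)=c(\Sigma)\,\Phi_{{}^\sigma\Sigma}({}^\sigma W).\tag{1}$$

### 3.2. Removing the boundary

Let $H=\mathrm{GL}_N\subset G=\mathrm{GL}_{N+1}$. Let $\mathcal Q^+$ consist of the stabilizers of $\langle e_1,\dots,e_i\rangle$ for $1\le i\le N$. Let $\mathcal Q^-$ consist of the stabilizers of $\langle e_1,\dots,e_i,e_{N+1}\rangle$ for $0\le i<N$. Write $N_Q$ for the unipotent radical of $Q$.

Let $J\subset G(\mathbb A_{K,f})$ be a neat compact open subgroup and $\theta$ a smooth character of $J$. Call $(J,\theta)$ *depleted* if $\theta$ is non-trivial on $J\cap h^{-1}N_Q(\mathbb A_{K,f})h$ for all $Q\in\mathcal Q^\pm$ and all $h\in H(\mathbb A_{K,f})$. For small $J_H\subset\ker\theta$, put
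$$Y=H(K)\backslash H(\mathbb A_K)/U(N)^dJ_H .$$
This is an oriented manifold of dimension $dN^2=b_{N+1}+b_N$.

**Lemma 3.2.** *Let $(J,\theta)$ be depleted and $V$ an irreducible algebraic representation.*

1. *A $(J,\theta)$-equivariant function of uniform moderate growth on $G(K)\backslash G(\mathbb A_K)$ is rapidly decreasing on $H(K)\backslash H(\mathbb A_K)$.*
2. *There is a map $\mathrm{res}_c:H^*(X_{N+1},V)^{J,\theta}\to H^*_c(Y,V)$ commuting with $\sigma$, which replaces $\theta$ by $\sigma\theta$. It satisfies*
$$\langle\mathrm{res}_c[\omega],[\omega']\rangle=\int_Y\omega\wedge\omega'$$
*for every closed $\theta$-equivariant form $\omega$ of uniform moderate growth and every closed $V^\vee$-valued form $\omega'$ on $Y$ of moderate growth and complementary degree.*

*Proof.* (1) Depletion forces the constant terms $\varphi_Q(h)$ to vanish for $Q\in\mathcal Q^\pm$ and $h\in H(\mathbb A_K)$. By reduction theory we may take $h=tk$, with $k$ in a compact set and $t=\mathrm{diag}(t_1\ge\dots\ge t_N)$ positive real. Sorting $t_1,\dots,t_N,1$ puts $h$ in a Siegel set for a Borel subgroup of $G$ whose maximal parabolics lie in $\mathcal Q^\pm$.

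Put $\|t\|=\max t_i^{\pm1}$. Some simple root $\alpha$ has $\alpha(t)\ge\|t\|^{1/N}$. The estimate $|\varphi-\varphi_{Q_\alpha}|(tk)\ll_M\alpha(t)^{-M}\|t\|^r$ of [MW, I.2.10] proves (1).

(2) View the $\theta$-part as the cohomology of a local system $\mathcal V$ on the Borel–Serre compactification $\bar X$ of level $J$. A boundary face is indexed by a parabolic $Q$ and a finite adelic point $g$. Let $Z$ be the union of the faces for which $\theta$ is non-trivial on $J\cap g^{-1}N_Q(\mathbb A_{K,f})g$. It is closed, since smaller parabolics have larger unipotent radicals.

Each face in $Z$ is fibred by nilmanifolds. On a fibre, $\mathcal V$ is a successive extension of copies of a non-trivial character of a nilpotent group, so it is acyclic. Hence $H^*(Z,\mathcal V)=0$ and
$$H^*_c(\bar X\setminus Z,\mathcal V)\cong H^*(\bar X,\mathcal V).$$
By the Siegel set description in (1), a sequence leaving every compact subset of $Y$ accumulates only in $Z$. So $Y\to\bar X\setminus Z$ is proper, and pull-back defines $\mathrm{res}_c$. This construction is topological and commutes with $\sigma$.

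Represent $[\omega]$ by a $\theta$-equivariant special form $\omega_0$ [GHM, §13]. Near each face, such a form is the geodesic pull-back of an $N_Q$-invariant form. It therefore vanishes near $Z$, and its restriction to $Y$ represents $\mathrm{res}_c[\omega]$. It has uniform moderate growth, being $N_Q$-invariant and finite under the split centre of the Levi near each face.

By Borel's regularization theorem [Bo], $\omega-\omega_0=d\beta$ with $\beta$ of uniform moderate growth. We may average $\beta$ to make it $\theta$-equivariant. By (1) and Stokes' theorem, $\int_Yd\beta\wedge\omega'=0$. ∎

### 3.3. The product formula

A *gap* of a type $\mathfrak x$ is an open interval between consecutive elements. We say $\mathfrak x$ *separates* a mixed $\Sigma$ of the opposite parity if the positions of $\Sigma$ lie in distinct gaps.

Let $\Pi$ be pure of rank $N+1$ and type $\mathfrak a\subset\frac N2+\mathbb Z$, and let $\Sigma$ have rank $N$. We say $(\Pi,\Sigma)$ *interlace* if $-\mathfrak a$ separates $\Sigma$. Then $s_i\pm\epsilon_i$ lie in the same gap as $s_i$. So $\Sigma$ is cohomological, and the branching law gives a non-zero rational $H$-invariant form on $V_\Pi\otimes V_\Sigma$.

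Let $Z_w(s,W,W')$ be the local Rankin–Selberg integral [JPSS], formed with rational measures. It is regular at $s=\frac12$, because all exponents are non-negative. Write $U$ for upper unipotent subgroups.

**Lemma 3.3.** *If $(\Pi,\Sigma)$ interlace, there are pure tensors $W\in\mathcal W(\Pi_f,\psi)$ and $W'\in\mathcal W(\Sigma_f,\psi^{-1})$ such that $W$ transforms under a depleted pair and every $Z_w(\frac12,W,W')$ is non-zero.*

*Proof.* We use Howe vectors at two places. Let $w_1$ be a place where all data are unramified, with uniformizer $\varpi$. Put
$$a=\mathrm{diag}(\varpi^{-2N},\dots,\varpi^{-2},1),\qquad J_1=a\,(1+\varpi M_{N+1}(\mathcal O))\,a^{-1},\qquad\theta_1(g)=\psi\Big(\sum_i g_{i,i+1}\Big).$$
Let $W_1$ be the $\theta_1$-projection of the normalized spherical vector. The Iwahori factorization gives $W_1(1)=1$.

Suppose $W_1(h)\ne0$ with $h\in H$. Equivariance under the unipotent elements of $J_1$ in the last column shows that $h_{N,i}-\delta_{N,i}\in\varpi^{1+2(N-i)}\mathcal O$. So $h$ has the last row of an element of $J_1\cap H$. Iterating with the preceding columns gives $h\in U_H(J_1\cap H)$. Hence the integral of $W_1$ against the spherical vector of $\Sigma_{w_1}$ is a non-zero constant.

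An $H$-conjugate of a member of $\mathcal Q^+$ stabilizes a non-zero subspace of $\langle e_1,\dots,e_N\rangle$. Conjugate by $a\in H$ and reduce modulo $\varpi$. Then $\theta_1$ is trivial on the unipotent radical only if the reduced subspace is stable under the shift $e_i\mapsto e_{i+1}$, $e_{N+1}\mapsto0$. This is impossible, as every non-zero stable subspace contains $e_{N+1}$. So the depletion condition holds for $\mathcal Q^+$.

Next choose an unramified place $w_2\neq w_1$ at which no Satake parameter of $\Pi\times\Sigma_1$ equals $1$. Such a place exists. The associated $\ell$-adic tensor product has no Hodge–Tate weight $0$, by interlacing. The Zariski closure of its image contains the Hodge–Tate cocharacter [Se], so $\det(1-g)$ is not identically zero on the image. Now apply Chebotarev's theorem.

At $w_2$ the factor $\gamma(\frac12,\Pi\times\Sigma)$ is finite. Construct the vector above for $\Pi^\vee$, and transport it to $\Pi$ by $g\mapsto{}^tg^{-1}$. This exchanges the $H$-conjugates of $\mathcal Q^+$ and $\mathcal Q^-$. The local functional equation shows that the resulting integral at $\frac12$ is non-zero.

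At the remaining places of $S$ take $W'_w(1)=1$, and take $W_w|_H$ with small support modulo $U_H$. Use spherical vectors elsewhere. ∎

**Theorem 3.4.** *If $(\Pi,\Sigma)$ interlace, then*
$$\sigma([\Pi,\Sigma])=c(\Pi)\,c'(\Sigma)\,[{}^\sigma\Pi,{}^\sigma\Sigma],$$
*where $c'(\Sigma)\neq0$ depends only on $\Sigma$, $\sigma$ and the type of $\Pi$.*

*Proof.* Take $W,W'$ from Lemma 3.3, and let $\varphi\in\Pi$, $\varphi'\in\Sigma$ have these finite components. By Lemma 3.2(1), the integral
$$\int_{H(K)\backslash H(\mathbb A_K)}\varphi(h)\varphi'(h)|\det h|^{s-1/2}dh$$
is entire in $s$. The constant terms of $\varphi$ along $\mathcal Q^+$ vanish on the whole mirabolic subgroup. This is all that the Piatetski-Shapiro–Shalika Fourier expansion requires. For $\mathrm{Re}\,s\gg0$ the integral therefore unfolds to $L(s,\Pi\times\Sigma)\prod_{w\in S}Z_w(s)$.

Continuing to $s=\frac12$ and applying Lemma 3.2(2), we get
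$$\langle\mathrm{res}_c\Phi_\Pi W,\Phi_\Sigma W'\rangle=m_\infty\,\mathrm{vol}(J_H)^{-1}\,[\Pi,\Sigma]\prod_{w\in S,\ w\nmid\infty}Z_w(\tfrac12,W,W').\tag{2}$$
Here $m_\infty$ is the archimedean modular symbol. It is non-zero by Jin–Liu–Sun [JLS], who prove this for all balanced pairs of generic cohomological representations, tempered or not.

Each $Z_w$ is a rational function of $q_w^{1/2-s}$ whose Laurent coefficients are finite sums. A change of variable gives
$$Z_w(\tfrac12,{}^\sigma W,{}^\sigma W')=\sigma\big(\omega_{\Sigma_w}(u)Z_w(\tfrac12,W,W')\big),$$
where $\omega_\Sigma$ is the central character. Apply $\sigma$ to (2), use (1), and compare with (2) for the conjugates. ∎

## 4. Asai values

Let $\Pi$ be pure with conjugate self-dual constituents. Put $\varepsilon=+$ if its type is half-integral and $\varepsilon=-$ otherwise. For each constituent, the Asai function of sign $-\varepsilon$ has a pole at $1$ [GHL, §6.1]. The value
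$$\lambda(\Pi)=L(1,\Pi,\mathrm{As}^{\varepsilon})$$
is finite and non-zero, and
$$\lambda(A\boxplus C)=\lambda(A)\lambda(C)L(1,A\times C^\vee).\tag{3}$$

The following proposition is due to [GHL] when both representations are cuspidal. We need to compare a cuspidal representation with an Eisenstein one.

**Proposition 4.1.** *If $\Pi,\Pi'$ are as above, cohomological and of the same type, then $\lambda(\Pi)^\flat/c(\Pi)=\lambda(\Pi')^\flat/c(\Pi')$.*

*Proof.* Let $\Pi$ have rank $N$, type $\mathfrak a$ and $k$ constituents. Put $V=V_\Pi$ and $t=\dim X_N-b_N=b_N+dN-1$.

Consider the locally symmetric space of $\mathrm{GL}_N/F$ formed with $\mathbb R_{>0}SO(N)^d$. It has dimension $t$ and maps properly to $X_N$. Weight it by $\eta^{N-1}\circ\det$ and by a rational $\mathrm{GL}_N(F)$-invariant form on $V^\vee$. At a small level $J$, Poincaré duality turns it into a class $z\in H^{b_N}(X_N,V)$ fixed by $\sigma$. Write its $\Pi$-component as $\Phi_\Pi W_\Pi$. By (1),
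$$W_{{}^\sigma\Pi}=c(\Pi)\,{}^\sigma W_\Pi.\tag{4}$$

Let $P$ be the mirabolic subgroup. Define
$$(W,W')=\int_{U\backslash P(K_S)}WW',\qquad\beta(W')=\int_{U\backslash P(F_S)}W'\,\eta^{N-1}(\det).$$
Let $\mathcal S$ be the space of $K_\infty$-finite, $\mathbb R_{>0}$-invariant pseudo-Eisenstein series attached to the cuspidal datum of $\Pi^\vee$. Integration against $\Pi$ gives a surjection $\mathcal S\to\mathcal W(\Pi^\vee,\psi^{-1})$, $\phi\mapsto W'_\phi$. By [BPCZ, §§1.3, 6.2, 8.1], it may be normalized so that, for $\varphi\in\Pi$,
$$\int\varphi\phi=a_S\,L^*(1,\Pi\times\Pi^\vee)\,(W_\varphi,W'_\phi),\qquad
\int_{\mathrm{GL}_N/F}\phi\,\eta^{N-1}=2^{-k}a'_S\,L^*(1,\Pi,\mathrm{As}^{-\varepsilon})\,\beta(W'_\phi).\tag{5}$$
The integrals are over the automorphic quotients modulo $\mathbb R_{>0}$, and stars denote leading Laurent coefficients. The non-zero constants $a_S,a'_S$ are independent of $\Pi$. The quotient of the two starred values is $\lambda(\Pi)$.

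Lift a degree $t$ relative Lie algebra cocycle with values in $\Pi^\vee\otimes V^\vee$ to a cochain with values in $\mathcal S\otimes V^\vee$. The lift is closed. Indeed, every $K_\infty$-type of $\mathcal S$ contains the weight $(-2a)_{a\in\mathfrak a}$ at each place. In $\wedge^i(\mathfrak g/\mathfrak k)\otimes V$ this extremal weight requires the root vectors of exactly one positive system, together with some Cartan vectors. So it occurs only for $b_N\le i\le t$, and there are no cochains in degree $t+1$.

The lift is rapidly decreasing, so it defines a compactly supported class [Bo]. It pairs trivially with every component of $z$ other than that of $\Pi$. By orthogonality of cuspidal data, only twists of the constituents by powers $|\cdot|^{\nu}$ need checking. Equality of infinitesimal characters gives $\{a+\nu_a\}=\{a-\nu_a\}=\mathfrak a$. So the $\nu_a$ are real, and summing squares shows that they vanish.

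Pair the lift with $z$ and use (5). For all $J$-fixed $W'$ we obtain
$$\lambda(\Pi)\,(W_\Pi,W')=2^{-k}\kappa\,\beta(W'),\tag{6}$$
where the integrals now involve only finite places. The constant $\kappa$ depends only on $\mathfrak a,S,J$. It is finite by Poincaré duality in relative Lie algebra cohomology. It is non-zero because the archimedean functional $\beta$ is non-zero on top-degree cohomology [Su, Thm. 1.5].

Choose $W'$ compactly supported on $U\backslash P$ with $\beta(W')\ne0$, and then choose $J$ fixing it. Both integrals in (6) are finite sums. The first is $\sigma$-equivariant. The second is equivariant up to a sign independent of $\Pi$. Comparing (6) with its analogue for ${}^\sigma\Pi$, and using (4), gives $\lambda(\Pi)^\flat/c(\Pi)=\pm\sigma(\kappa)/\kappa$. The same $S$ and $J$ may be used for $\Pi'$. ∎

## 5. Auxiliary representations with non-zero central values

Call a finite list of pure cuspidal representations $\rho_i$ *free* if the $\rho_i$ and the $\rho_i^*$ are pairwise non-isomorphic.

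Any list without repetitions becomes free after twisting by a suitable finite-order character $\mu$. Take $\mu$ ramified at exactly one of two conjugate places where all the $\rho_i$ are unramified. We may also make $\mu$ unramified at any given finite set of places, and make the order of $\mu/\mu^*$ arbitrarily large.

**Proposition 5.1.** *For each odd $N=2m+1\ge3$ there is $M(N)\ge2$, independent of $F$, with the following property. Suppose given:*

- *a free list $\rho_i$ of total rank at most $m$;*
- *a type $\mathfrak t\subset\mathbb Z$ with $N$ elements and gaps of length at least $M(N)$;*
- *a finite set $T$ of places of $F$, split in $K$, above which $\xi$ and the $\rho_i$ are unramified;*
- *a place $w\in T$ with residue field $k_w$, and an irreducible cuspidal representation $\bar\pi$ of $\mathrm{GL}_N(k_w)$.*

*Then there is a conjugate self-dual cuspidal $\tau$ of type $\mathfrak t$ with $L(\frac12,\rho_i\times\tau)\ne0$ for all $i$. It is unramified above $T\setminus\{w\}$. At a place above $w$ it is a depth-zero supercuspidal containing $\bar\pi$.*

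*Proof.* Add characters unramified above $T$ to obtain a free list of total rank $m$. Let $H=U(2m)\subset G=U(2m+1)$ be the quasi-split groups for $K/F$. Let $I$ be the representation of $H(\mathbb A_F)$ induced from $\boxtimes\rho_i$. By freeness, the unitary Eisenstein map on $I$ is injective. Its image consists of integrable functions on $[H]=H(F)\backslash H(\mathbb A_F)$.

We choose $f=\otimes f_v$ on $G(\mathbb A_F)$ with $I_v(f_v|_H)\ne0$ for every $v$.

At infinity, take the generic discrete series with infinitesimal character $\mathfrak t$. It is integrable if $M(N)$ is large [TV]. The integral of its matrix coefficients against those of the unitary principal series $I_v$ is not identically zero. Indeed, [BP, Prop. 7.4.1] reduces this to the Whittaker case, where it follows from genericity by [BP, Thm. 7.2.1]. Let $f_v$ be a suitable matrix coefficient, finite under the maximal compact subgroup.

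At $w$, take the character of $\bar\pi$, inflated to $\mathrm{GL}_N(\mathcal O_w)$ and extended by zero. The restriction of $\bar\pi$ to $\mathrm{GL}_{N-1}(k_w)$ is the Gelfand–Graev representation. Both it and $I_w$ contain the finite Steinberg representation, so $I_w(f_w|_H)\neq0$.

At the other places take characteristic functions of compact open subgroups. These are hyperspecial at $T\setminus\{w\}$ and almost everywhere, and small at the remaining places.

There are then an Eisenstein series $\mathcal E$ in the image of $I$, and $x\in H(\mathbb A_F)$, with $\int_{H(\mathbb A_F)}f(h)\mathcal E(xh)\,dh\ne0$. The Poincaré series $\mathcal P(g)=\sum_{\gamma\in G(F)}f(x^{-1}\gamma g)$ is a cusp form, and the series of absolute values is bounded. So the following expansion converges absolutely:
$$\int_{[H]}\mathcal P\,\mathcal E=\sum_{\gamma\in G(F)/H(F)}\int_{H(\mathbb A_F)}f(x^{-1}\gamma h)\,\mathcal E(h)\,dh .$$
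At one finite place $v_0\notin T$, let the support of $f_{v_0}$ decrease to its intersection with $H(F_{v_0})$. The term $\gamma=1$ is unchanged and non-zero. The sum of the other terms tends to zero by dominated convergence. Hence some cuspidal constituent $\pi$ of some $\mathcal P$ has a non-zero period against $\mathcal E$.

Deform $\mathcal E$ along the Siegel parabolic into its region of convergence. There the period unfolds to the Whittaker model of $\pi$ [GPR], so $\pi$ is globally generic. It therefore has a base change $\tau$, compatible at archimedean and split places ([KK], [CPS]; see also [Mo]). The component at $w$ makes $\tau$ cuspidal.

Finally, Beuzart-Plessis and Chaudouard [BPC, §1.2] prove that for a free list a non-zero period implies $L(\frac12,\tau\times\boxplus_i(\rho_i\boxplus\rho_i^*))\ne0$. ∎

**Corollary 5.2.** *Let $\rho_i$ be a finite list of pure cuspidal representations and $\mathfrak b$ a type. There is a pure $B=\boxplus_{b\in\mathfrak b}\tau_b$ with $L(\frac12,\rho_i\times B)\neq0$ for all $i$, where $\tau_b$ is cuspidal of type $\{b\}\cup\mathfrak f_b$ and $|\mathfrak f_b|$ is even.*

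*The points of $\bigcup\mathfrak f_b$ may be taken arbitrarily far apart, and arbitrarily large or arbitrarily negative. We may arrange that the list $(\tau_b)$ is free. If $(\rho_i)$ is free, we may instead take every $\tau_b$ conjugate self-dual.*

*Proof.* For each $b$, apply Proposition 5.1 to the $\rho_i\nu$ and twist the result by $\nu$. Here $\nu=\mu$ or $\mu\xi$, according to the parity of $\mathfrak b$. If $\mu/\mu^*$ has order greater than $N$, central characters show that $\tau_b\not\cong\tau_b^*$. If $(\rho_i)$ is free we may take $\mu=1$. ∎

## 6. Isolating one factor

Fix pure representations $A,A'$ of the same type $\mathfrak a$.

**Lemma 6.1.** *Suppose a type $\mathfrak x\supset-\mathfrak a$ separates $\Sigma$ and $\Sigma'$, and that they occupy the same gaps. Then there are a pure $C$ and a mixed $\Lambda$ such that each of $A\boxplus C$, $A'\boxplus C$ interlaces with each of $\Sigma\boxplus\Lambda$, $\Sigma'\boxplus\Lambda$, and*
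$$[A,\Lambda]\,[A',\Lambda]\,[C,\Sigma]\,[C,\Sigma']\,[C,\Lambda]\ne0.$$

*Proof.* Adding a point at the top if necessary, assume $\mathfrak x\subset\frac{|\mathfrak x|-1}2+\mathbb Z$. Choose a point of the opposite parity in each empty gap. Corollary 5.2 gives a pure $\Lambda_0$ with $[A,\Lambda_0][A',\Lambda_0]\ne0$. Its type consists of the chosen points and a set $\mathfrak f$ of large, widely spaced points, with $|\mathfrak f|$ even.

Apply the corollary again to get $C$, with non-zero central values against $\Lambda_0$ and against the parts $\Sigma_0,\Sigma'_0$, such that $C^\vee$ has type
$$(\mathfrak x\setminus(-\mathfrak a))\cup(\mathfrak f+\tfrac12)\cup\mathfrak f'.$$
Here $\mathfrak f'$ consists of an even number of still larger, widely spaced points. Put $\Lambda=\Lambda_0\boxplus\boxplus_{x\in\mathfrak f'}\chi_{x-1}$. Every gap is now filled exactly once. The remaining $L$-values are at $s=1$, so they are non-zero. ∎

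Taking $A'=A$ and $\Sigma'=\Sigma$ pure, Theorem 3.4 shows that $[A,\Sigma]\ne0$ implies $[A,\Sigma]^\sigma\ne0$. The converse follows by using $\sigma^{-1}$.

Call a mixed $\Sigma$ *good* if $[A,\Sigma]$ and $[A',\Sigma]$ are defined and non-zero. For good $\Sigma$ we can therefore put
$$R(\Sigma)=\big([A,\Sigma]/[A',\Sigma]\big)^\flat .$$
This is multiplicative in isobaric sums. If $\Sigma,\Sigma'$ in Lemma 6.1 are good, Theorem 3.4 gives
$$R(\Sigma)R(\Lambda)=\frac{c(A\boxplus C)}{c(A'\boxplus C)}=R(\Sigma')R(\Lambda),\qquad\text{so}\qquad R(\Sigma)=R(\Sigma').\tag{7}$$
For pure $\Sigma,\Sigma'$ of the same type, this and the invariance of vanishing prove the following.

**Theorem B.** *Let $A,A'$ be pure of one type, and let $B,B'$ be pure of one type of the opposite parity. If the denominator is non-zero, then*
$$x=\frac{L(\frac12,A\times B)\,L(\frac12,A'\times B')}{L(\frac12,A\times B')\,L(\frac12,A'\times B)}$$
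*satisfies $\sigma(x)=x^\sigma$ for all $\sigma\in\mathrm{Aut}(\mathbb C/K^{\rm gal})$. In particular, $x$ is algebraic.*

We need a finer statement, which factors $R$ over the positions.

**Proposition 6.2.** *There are numbers $e(b)\in\mathbb C^\times$, indexed by $b$ of parity opposite to $\mathfrak a$, with the following property. If $\Sigma$ is good and is separated by a type containing $-\mathfrak a$, then*
$$R(\Sigma)=\prod_ie(b_i)\quad\text{for any choice of } b_i\in\{s_i\pm\epsilon_i\}.$$
*The function $e$ is constant on each component of $\mathbb R\setminus(-\mathfrak a)$.*

*Proof.* By (7), $R(\chi_x)$ has a constant value $e_\infty$ for $x>\max(-\mathfrak a)$.

A *$b$-block* is a good pure $\tau$ of type $\{b\}\cup\mathfrak f$, where the points of $\mathfrak f$ exceed $\max(\{b\}\cup-\mathfrak a)+4$ and are at least $4$ apart. Blocks exist by Corollary 5.2. Put $e(\tau)=R(\tau)e_\infty^{-|\mathfrak f|}$ and $\chi(\mathfrak f)=\boxplus_{y\in\mathfrak f}\chi_{y+1/2}$.

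Let $\tau,\tau'$ be $b$-blocks with $\mathfrak f'$ far above $\mathfrak f$. Apply (7) to $\tau\boxplus\chi(\mathfrak f')$ and $\tau'\boxplus\chi(\mathfrak f)$. For the separating type use $-\mathfrak a$, the points $b\pm\frac12$, and the points $y+\frac32$ with $y\in\mathfrak f\cup\mathfrak f'$. This gives $e(\tau)=e(\tau')$. Any two blocks can be compared with a third, so $e(b)=e(\tau)$ is well defined.

Given $\Sigma$, choose $b_i$-blocks $\tau_i$ whose sets $\mathfrak f_i$ are far apart and far above its separating type. Applying (7) in the same way to $\Sigma\boxplus\chi(\bigcup\mathfrak f_i)$ and $\boxplus\tau_i$ gives the product formula. For $\Sigma=\chi_x$ with $x\notin-\mathfrak a$, it gives $e(x-\frac12)=e(x+\frac12)$. ∎

**Proposition 6.3.** *Suppose $A,A'$ are cohomological with conjugate self-dual constituents. Then*
$$\big(\lambda(A)/\lambda(A')\big)^\flat=\prod_be(b),$$
*with one point $b$ from each gap of $-\mathfrak a$.*

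*Proof.* Run the proof of Lemma 6.1 with $\mathfrak x=-\mathfrak a$ and with $\Sigma,\Sigma'$ empty. By Corollary 5.2 we may take the constituents of $\Lambda_0$ free, and then those of $C$ conjugate self-dual. By (7), Proposition 4.1 and (3),
$$R(\Lambda)=\Big(\frac{\lambda(A\boxplus C)}{\lambda(A'\boxplus C)}\Big)^\flat=\Big(\frac{\lambda(A)}{\lambda(A')}\Big)^\flat R(C^\vee|\cdot|^{1/2}).$$
By Proposition 6.2, the left side is $e_\infty^{|\mathfrak f|+|\mathfrak f'|}\prod e(b)$ and the last factor is $e_\infty^{|\mathfrak f|+|\mathfrak f'|}$. ∎

## 7. Tensoring with the elliptic curve

We need $E\otimes\tau$ to be automorphic. Extending the field after choosing $\tau$ could destroy the non-vanishing of central values, so we choose the field first.

**Proposition 7.1.** *Let $\mathcal T$ be a finite set of integral types, each of odd size at least $3$ and with gaps of length at least $2$. There are primes $p\ne q$, split in $K_0$ and prime to the conductors of $E$ and $\xi$, and a totally real Galois field $F_*$, with the following properties. For every $F\subset F_*$ with $F_*/F$ solvable:*

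1. *$E$ is modular over $F$.*
2. *For each $\mathfrak t\in\mathcal T$ there are a split place $w$ of $F$, prime to $pq$ and the conductors, and a cuspidal $\bar\pi$, such that the following holds. Let $\tau$ be conjugate self-dual cuspidal of type $\mathfrak t$, unramified above $pq$, and containing $\bar\pi$ at a place above $w$. Then $E\otimes\tau$ is automorphic, pure cuspidal of type $\mathfrak t\pm\frac12$.*

*The field $F_*$ may be taken linearly disjoint from any given number field.*

*Proof.* Let $E_0/\mathbb Q$ have complex multiplication by a field other than $K_0$. Choose large $p,q$ as in the statement, of good reduction for $E_0$. We require them to exceed $4|\mathfrak t|+2$ and $\max\mathfrak t-\min\mathfrak t+2$ for all $\mathfrak t\in\mathcal T$. For large primes, $E[p]$ is absolutely irreducible over $K_0(\zeta_p)$, and $E_0[q]$ over $K_0(\zeta_q)$.

Consider the moduli curve of elliptic curves $E_1$ with symplectic isomorphisms $E_1[p]\cong E[p]$ and $E_1[q]\cong E_0[q]$. It is smooth and geometrically connected. The curve $E$ gives a real point, and a point of good reduction over an unramified extension of $\mathbb Q_p$. The curve $E_0$ gives such a point at $q$.

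Moret-Bailly's theorem [HSBT, Prop. 2.1] now gives a totally real Galois field $F_*$, unramified at $p,q$, and a point $E_1/F_*$ with good reduction above $p,q$. We may take $F_*$ linearly disjoint from the compositum of $K_0(E[p],E_0[q])$ with the given field. Put $K_*=F_*K_0$.

Let $N=|\mathfrak t|$. Take $w$ above a large prime $\ell$ that splits completely in $M=K_*(E[p],E_0[q])$. By Zsigmondy's theorem there is a prime $r$ modulo which $\ell$ has order $N$. Since $\ell\equiv1\pmod{pq}$, we have $r\ne p,q$. Let $\bar\pi$ correspond to a character of $\mathbb F_{\ell^N}^\times$ of order $r$.

For $\tau$ as in (2) and $l\in\{p,q\}$, let $r_l(\tau)$ be its Galois representation. Inertia above $w$ acts on $\bar r_l(\tau)$ by $N$ distinct characters, permuted transitively by Frobenius. So $\bar r_l(\tau)$ is irreducible over $M$. The relevant $l$-torsion module is trivial over $M$ and absolutely irreducible over $K_*(\zeta_l)$. Their tensor product is therefore irreducible over $K_*(\zeta_l)$.

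We use the lifting theorem [BLGGT, Thm. 4.2.1] in the following form. Let $\varrho$ be an $n$-dimensional regular, polarized, potentially diagonalizable $l$-adic representation over a CM field not containing $\zeta_l$, with $l\ge2(n+1)$. Suppose that $\bar\varrho$ is irreducible after adjoining $\zeta_l$ and has a potentially diagonalizable automorphic polarized lift. Then $\varrho$ is automorphic.

The tensor products of $r_l(\tau)$ with $H^1(E_0)$, $H^1(E_1)$ and $H^1(E)$ are regular and polarized. They are potentially diagonalizable, because each factor is crystalline in the Fontaine–Laffaille range [BLGGT, §1.4].

Over $K_*$, the product with $E_0$ is automorphic by solvable base change and automorphic induction [AC]. Lifting at $q$ gives the product with $E_1$. Lifting at $p$ then gives the product with $E$. Solvable descent [BLGGT, Lemma 2.2.2] proves (2). The same argument with $\tau=1$, descending to $F$, proves (1). ∎

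## 8. Proof of Theorem A

Fix $j\ge1$. Consider all triples $(n,t,N)$ with
$$2\le n\le j,\qquad t\in\tfrac{n+1}2+\mathbb Z,\quad|t|\le\tfrac{n+1}2,\qquad N\in\{10j+3,\,10j+5\}.$$
For each, fix a type $\mathfrak t$ consisting of $t$ and $N-1$ points greater than $n$, with gaps of length at least $M(N)$. Let $\mathcal T$ consist of these types, shifted by $-\frac12$ when they are half-integral.

Take $F_*$ from Proposition 7.1 and fix $\sigma\in\mathrm{Aut}(\mathbb C/F_*K_0)$. In Steps 1–3, $F\subset F_*$ is any subfield with $F_*/F$ solvable.

Let $\mathbf f$ be the unitary automorphic representation of $E/F$. Let $\mathbf g$ be the automorphic induction of $\xi$ from $K$ to $F$. Both have parallel weight $2$ and trivial central character. The symmetric powers of $\mathbf f$ are cuspidal automorphic by Newton–Thorne [NT]. Put $\mathfrak a_n=\{\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\}$ and
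$$S_n=(\mathrm{Sym}^{n-1}\mathbf f)_K,\qquad S'_n=(\mathrm{Sym}^{n-1}\mathbf g)_K=\boxplus_{a\in\mathfrak a_n}\xi^{2a}.$$
Both are pure of type $\mathfrak a_n$, and ${}^\sigma S_n=S_n$. Let $R_n$ and $e_n$ be the functions of §6 for $(A,A')=(S_n,S_n')$. Note that $e_1=1$.

### Step 1. A recursion

We claim that for $2\le n\le j$ and all $t\in\frac{n+1}2+\mathbb Z$,
$$e_{n+1}(t)\,e_{n-1}(t)=e_n(t+\tfrac12)\,e_n(t-\tfrac12)\prod_{a\in\mathfrak a_n}e_2(t+a).\tag{8}$$

Consider the list $S_{n+1}$, $S_{n-1}$, $\xi^{2a}$ for $a\in\mathfrak a_{n+1}$, and $S_2\xi^{2a}$ for $a\in\mathfrak a_n$. Its total rank is $5n+1$. Remove repetitions. Twist it by $\nu=\mu$ or $\mu\xi$ as in Corollary 5.2, with $\mu$ unramified above $p$, $q$ and $w$.

Apply Proposition 5.1 with the local conditions of Proposition 7.1, and twist the result by $\nu$. For each chosen $\mathfrak t$ we obtain a pure $\tau$ of type $\mathfrak t$. It has non-zero central value against every member of the list, and $S_2\otimes\tau$ is automorphic and pure.

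The Clebsch–Gordan rule $S_n\otimes S_2=S_{n+1}\oplus S_{n-1}$, and its primed version, give
$$\frac{[S_{n+1},\tau]\,[S_{n-1},\tau]}{[S'_{n+1},\tau]\,[S'_{n-1},\tau]}
=\frac{[S_n,S_2\otimes\tau]}{[S'_n,S_2\otimes\tau]}\prod_{a\in\mathfrak a_n}\frac{[S_2,\xi^{2a}\tau]}{[S'_2,\xi^{2a}\tau]}.$$
Every term is a product of the non-zero values just arranged.

Let $\Delta(t)$ be the quotient of the two sides of (8). Applying $\flat$ and Proposition 6.2 gives $\prod_{y\in\mathfrak t}\Delta(y)=1$. The function $\Delta$ is constant on each of the two rays $|t|\ge\frac{n+1}2$. Let $\Delta_+$ be its value on the right ray.

Then $\Delta(t)\Delta_+^{N-1}=1$ for $|t|\le\frac{n+1}2$ and both values of $N$. So $\Delta_+^2=1$. As $N-1$ is even, $\Delta(t)=1$ in this range, and hence everywhere. This proves (8).

### Step 2. The initial values

Let $\mathbf h$ be the automorphic induction of $\xi^3$, of parallel weight $4$. By Proposition 6.2, for $b\ne0$,
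$$e_2(b)=R_2(\chi_{\pm3/2})=\big(L(1,\mathbf f\times\mathbf h)/L(1,\mathbf g\times\mathbf h)\big)^\flat .$$
Shimura's theorem [Sh, Thm. 4.2] expresses each of these critical values, equivariantly, through the Petersson norm of $\mathbf h$ and factors depending only on weights and central characters. These data are the same for $\mathbf f$ and $\mathbf g$. Hence $e_2(b)=1$ for $b\ne0$. Put $v=e_2(0)$.

By (8) and induction, $e_n(b)=1$ for $|b|\ge n/2$ and $n\le j+1$. So $P_n=\prod_be_n(b)$ is a finite product. Multiplying (8) over all $t$ gives $P_{n+1}P_{n-1}=P_n^2v^n$. Since $P_1=1$ and $P_2=v$,
$$P_{i+1}/P_i=v^{i(i+1)/2}\qquad(1\le i\le j).\tag{9}$$

### Step 3. The relation over $F$

Put $L_i(F)=L(1,\mathrm{Sym}^{2i}\mathbf f\otimes\eta^{i+1})$, and define $L'_i(F)$ likewise with $\mathbf g$. These values are finite and non-zero.

For a base change, $\mathrm{As}^+=\mathrm{Sym}^2\oplus(\wedge^2\otimes\eta)$ and $\mathrm{As}^-=\mathrm{As}^+\otimes\eta$. Decomposing the symmetric and exterior squares of $\mathrm{Sym}^{n-1}$ gives
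$$\lambda(S_n)=\prod_{i=0}^{n-1}L_i(F),\qquad\lambda(S'_n)=\prod_{i=0}^{n-1}L'_i(F).$$
Proposition 6.3 says that $(\lambda(S_n)/\lambda(S_n'))^\flat=P_n$. By (9), $(L_i(F)/L_i'(F))^\flat=v^{i(i+1)/2}$. With $m=j(j+1)/2$, we conclude that
$$\Xi(F)=\frac{L_j(F)/L_1(F)^m}{L'_j(F)/L'_1(F)^m}\qquad\text{satisfies}\qquad\Xi(F)^\flat=1.\tag{10}$$

### Step 4. Descent to $\mathbb Q$

By Solomon's induction theorem, the trivial character of $\mathrm{Gal}(F_*/\mathbb Q)$ equals $\sum n_i\,\mathrm{Ind}_{H_i}1$, with $n_i\in\mathbb Z$ and each $H_i$ solvable. Artin formalism gives $\Xi(\mathbb Q)=\prod\Xi(F_*^{H_i})^{n_i}$, where every $L$-value involved is finite and non-zero. So $\Xi(\mathbb Q)^\flat=1$ by (10).

On the CM side,
$$L'_j(\mathbb Q)=L(1,\eta)\prod_{i=1}^jL(1,\xi^{2i}).$$
Put $\Omega_\eta=\pi/\sqrt D$, so that $L(1,\eta)\in\mathbb Q^\times\Omega_\eta$. Deligne's conjecture is known for Hecke characters of $K_0$ [Bl]. It gives periods $\Omega(\xi)$, independent of $i$, such that
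$$L(1,\xi^{2i})\big/\big(\Omega_\eta^{1-i}\,\Omega(\xi)^{2i}\big)$$
is $\mathrm{Aut}(\mathbb C/K_0)$-equivariant for all $i\ge1$.

The period $\Omega(\xi)$ cancels in $L'_j(\mathbb Q)/L'_1(\mathbb Q)^m$, leaving $\Omega_\eta^{1-j^2}$. Hence the real number
$$y=\frac{L_j(\mathbb Q)}{\Omega_\eta^{1-j^2}\,L_1(\mathbb Q)^m}$$
is fixed by every $\sigma\in\mathrm{Aut}(\mathbb C/F_*K_0)$. So $y\in F_*K_0$.

Repeat the argument with a second field $F_*$, linearly disjoint from the first $F_*K_0$. It follows that $y\in K_0\cap\mathbb R=\mathbb Q$.

Finally, $L_1(\mathbb Q)\in\mathbb Q^\times\pi\,\Omega_E$, by Rankin's formula for the Petersson norm and a modular parametrization of $E$. The omitted Euler factors are non-zero rational numbers, by purity. Therefore
$$L(j+1,\mathrm{Sym}^{2j}E\otimes\eta^{j+1})\in\mathbb Q^\times(\pi/\sqrt D)^{1-j^2}(\pi\Omega_E)^{j(j+1)/2},$$
which is Theorem A. ∎
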